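\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algorithmic,booktabs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{restatedMain}{Theorem \ref{thm:main}}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{List Edge Coloring with $\Delta+\polylog n$ Colors Is in NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm, with polylogarithmic span and polynomial work, that colors the edges of a simple graph from arbitrary lists of size $\Delta+\polylog n$. Here $\Delta$ may be the maximum degree, or merely the largest number of lists at one vertex that contain the same color. The published algorithms with polylogarithmic span for general graphs use $\Delta+\tilde O(\sqrt\Delta)$ colors even when all lists are equal. Our result follows from a general theorem on rounding fractional list edge colorings in $\NC$. The main tool is a version of the R\"odl nibble that makes each decision in many small steps and cancels the fluctuations of every step by solving a linear system.
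\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a simple graph in which every edge $e$ has a \defn{list} $L(e)$ of permitted colors. A \defn{proper $L$-edge coloring} gives each edge a color from its list so that edges with a common endpoint get different colors. Lists appear as soon as some colors are unavailable in some places, for instance when part of the graph has already been colored. If the maximum degree is $\Delta$ and all lists are equal, then $\Delta+1$ colors suffice by Vizing's theorem~\cite{vizing64}. Vizing conjectured that $\Delta+1$ colors suffice for arbitrary lists as well~\cite{vizing76}. We ask how close to $\Delta$ a fast parallel algorithm can get.

\begin{problem}[List edge coloring]\label{prob:list}
Given a simple graph of maximum degree $\Delta$ and lists of size at least $\Delta+s$, find a proper $L$-edge coloring.
\end{problem}

For equal lists and $s=1$, the problem can be solved sequentially in near-linear time~\cite{assadi}. In parallel, Fineman and Mohammadi~\cite{FM} obtained $\tilde O(\Delta^2)$ span, and Giliberti, Hajiaghayi and Yun~\cite{GHY} then obtained $\tilde O(\min\{\Delta,\sqrt n\})$.\footnote{The notation $\tilde O$ suppresses factors polylogarithmic in $n$.} These algorithms exchange two colors along alternating paths. With lists this move is not available, since an edge on the path may not have the other color.

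The methods that do achieve polylogarithmic span rely on random choices, such as a random split of the vertices~\cite{KS} or a random partial coloring~\cite{DGP}. Each random choice disturbs the degrees by about $\sqrt\Delta$, and the disturbance is paid for with extra colors. This is the source of the bound $\Delta+\tilde O(\sqrt\Delta)$ of Karloff and Shmoys~\cite{KS}. We show that the disturbance can be cancelled instead, in parallel and for arbitrary lists.

\paragraph{Fractional colorings.}
Our algorithm does not use the degree bound itself. It only needs a well-spread solution of the natural linear relaxation, so we solve the following more general problem. Problem~\ref{prob:list} is the case in which all weights are $1$.

\begin{problem}[Rounding]\label{prob:round}
We are given a simple graph with lists, an integer $\Delta\ge1$, and rational weights $p(e,c)\in[0,1]$ that vanish for $c\notin L(e)$ and satisfy
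\[
\sum_{e\ni v}p(e,c)\le\Delta\quad\text{for every vertex $v$ and color $c$},\qquad
\sum_{c}p(e,c)\ge\Delta+s\quad\text{for every edge $e$}.
\]
Find a proper $L$-edge coloring.
\end{problem}

\subsection*{Results}
Throughout, $n$ is an upper bound on the number of vertices and on the length of each list. In Problem~\ref{prob:list} the lists can be truncated, so $n$ may be taken polynomial in $|V|$.

\begin{theorem}[Parallel rounding]\label{thm:main}
There is a constant $C$ and a deterministic PRAM algorithm that solves Problem~\ref{prob:round} for $s=C\log^{93}n$ with $\polylog n$ span and polynomial work.
\end{theorem}

The \defn{color degree} of a list assignment is the maximum, over vertices $v$ and colors $c$, of the number of edges at $v$ whose lists contain $c$. It is at most the maximum degree and can be much smaller.

\begin{corollary}[List edge coloring]\label{cor:main}
For a suitable constant $C$, each of the following can be computed in $\NC$ for simple graphs.
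\begin{enumerate}[label=(\alph*)]
\item A proper $L$-edge coloring, if the color degree is at most $\Delta$ and all lists have size at least $\Delta+C\log^{93}n$. In particular, Problem~\ref{prob:list} is in $\NC$ for $s=C\log^{93}n$.
\item A proper $L$-edge coloring, if for some $0<\varepsilon\le1$ the list of every edge $uv$ has size at least $(1+\varepsilon)\max\{\deg u,\deg v\}$ and at least $(C/\varepsilon)\log^{93}n$.
\item A proper total coloring from lists, if the maximum degree is $\Delta$ and every vertex and edge has a list of size at least $\Delta+C\log^{93}n$.
\end{enumerate}
\end{corollary}

We have not tried to optimize the exponent. The algorithm is not work efficient, because it solves general linear systems. Its additive term depends on $n$, so it does not settle Vizing's conjecture, and it improves on the earlier bounds only when $\Delta$ exceeds a fixed power of $\log n$.

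\subsection*{Overview of the Algorithm}
Giving color $c$ to the edge $e=uv$ uses up three resources: the edge $e$ and the two \emph{slots} $(u,c)$ and $(v,c)$. A coloring is therefore a matching of such triples that covers all edges. We maintain a fractional matching in which every resource has load exactly $1$, where unused capacity is stored as the weight of a singleton. The R\"odl nibble~\cite{rodl} repeatedly selects a few triples, deletes the triples that meet them, and scales up the rest. This preserves the loads only up to fluctuations of order $\Delta^{-1/2}$.

\paragraph{Cancelling the fluctuations.}
After every change we restore all loads by a weighted least-squares correction. An arbitrary load error of size $\Delta^{-1/2}$ cannot be corrected. In a regular bipartite graph, for example, no reweighting of the edges raises the loads on one side and lowers them on the other. Our errors, however, come from changes to the weights themselves, and this keeps them small in exactly the directions that are expensive to correct. We show that a singleton weight of $K=\polylog n$ times the weight of a triple suffices to keep the corrections at relative size about $K^{-1/2}$.

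\paragraph{Deciding slowly.}
Selecting a triple destroys its neighbors, so the linear system for the correction would depend on the very choices it has to correct. We avoid this by never deciding anything in one step. We pick a matching of candidates and let the weight of each candidate take small steps up or down until it is essentially $0$ or $1$. No weight drops to zero along the way, so each linear system can be fixed before the directions of the steps are chosen.

\paragraph{Processing the palette in phases.}
If all colors were used at the same rate, a color would stay available to an edge only while both of its slots stay free. Lists would then shrink quadratically and run out when about $\sqrt\Delta$ edges remain at a vertex. We instead split the palette into classes of geometrically decreasing size and finish one class before touching the next. Each class costs $O(K)$ extra colors.

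\paragraph{Removing the randomness.}
Everything that we need to control in a step is a sum of independent terms, and there are only polynomially many such sums. Good outcomes can then be found in $\NC$ by known methods.

\subsection*{Related Work}
For equal lists, Lev, Pippenger and Valiant~\cite{LPV} color bipartite graphs with $\Delta$ colors in $\NC$. The line of work on $\Delta+1$ colors in general graphs starts with~\cite{KS} and includes~\cite{EK,FM,GHY}. Ghaffari and Grunau~\cite{GG} give a deterministic version of the $\Delta+\tilde O(\sqrt\Delta)$ algorithm of~\cite{KS}. For arbitrary lists, size $2\Delta-1$ can be handled in $\NC$ by a maximal independent set computation~\cite{luby}. Chang and Dolatabadi~\cite{CD} give a deterministic distributed algorithm below this threshold and survey the randomized ones. Table~\ref{tab:related} compares the main bounds.

Galvin~\cite{galvin} proved that lists of size $\Delta$ suffice in bipartite graphs. For general graphs, Kahn~\cite{kahn} proved the bound $\Delta+o(\Delta)$. H\"aggkvist and Janssen~\cite{HJ} sharpened it, and Molloy and Reed~\cite{MR} reached $\Delta+O(\sqrt\Delta\log^4\Delta)$. Molloy~\cite{molloy} has announced $\Delta+\Delta^{2/5}\polylog\Delta$. These theorems do not reach our list sizes when $\Delta$ is large, so our analysis assumes no existence result. The closest precedent for Problem~\ref{prob:round} is the weighted theorem of Bonamy, Delcourt, Lang and Postle~\cite{BDLP}, which allows slack $s=\varepsilon\Delta$ for constant $\varepsilon$. Corollary~\ref{cor:main}(b) is derived in the same way as their local theorem. Gould and Kelly~\cite{GK} discuss why square-root fluctuations limit the ordinary nibble.

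Several of our ingredients have a history. Random walks that preserve linear constraints are used in discrepancy minimization~\cite{bansal,LM}, and revealing a decision gradually is the idea behind stochastic localization~\cite{eldan}. Our energy estimate is an effective-resistance bound in the spirit of~\cite{SS}. The schedule in Lemma~\ref{lem:nibble} is the polynomial design of Nisan and Wigderson~\cite{NW}.

\begin{table}[t]
\centering\small
\begin{tabular}{lccc}
\toprule
\textbf{Source} & \textbf{Colors} & \textbf{Lists} & \textbf{Span}\\
\midrule
Fineman and Mohammadi~\cite{FM} & $\Delta+1$ & equal & $\tilde O(\Delta^2)$, randomized\\
Giliberti et al.~\cite{GHY} & $\Delta+1$ & equal & $\tilde O(\min\{\Delta,\sqrt n\})$\\
Karloff and Shmoys~\cite{KS}; \cite{GG} & $\Delta+\tilde O(\sqrt\Delta)$ & equal & $\polylog n$\\
Luby~\cite{luby} & $2\Delta-1$ & arbitrary & $\polylog n$\\
This paper & $\Delta+\polylog n$ & arbitrary & $\polylog n$\\
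\bottomrule
\end{tabular}
\caption{Parallel edge coloring of general simple graphs with polynomial work.}
\label{tab:related}
\end{table}

\subsection*{Roadmap}
Section~\ref{sec:prelim} sets up notation and quotes the tools we use. Section~\ref{sec:blocks} develops the correction step and the choice of candidates. Section~\ref{sec:alg} assembles them into the algorithm and proves the results. Appendix~\ref{sec:appendix} treats derandomization and numerical precision.

\section{Preliminaries}\label{sec:prelim}
We fix the parameters
\[
\lambda=\lceil\log_2 n\rceil,\qquad \theta=\lambda^{-6},\qquad \tau=\lambda^{-7},\qquad K=\lambda^{90},\qquad \ell=\Delta+\lambda^{3}K .
\]
We may assume that $n$ exceeds any given constant. Indeed, the weights of an edge sum to at most $n$, so a large $C$ excludes all small instances that have an edge.

Round every $p(e,c)$ down to a multiple of $1/n$, which costs each edge at most $1$. Then lower the weights, keeping them multiples of $1/n$, until $\sum_c p(e,c)=\ell$ for every $e$. Remove colors of weight zero from the lists. Note that $\ell\le n$.

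\begin{definition}[Elements and options]
A \defn{slot} is a pair $(v,c)$ such that $c\in L(e)$ for some edge $e$ at $v$. The \defn{elements} are the edges and the slots. For $e=uv$ and $c\in L(e)$, we call $g_{e,c}=\{e,(u,c),(v,c)\}$ a \defn{triple}. The \defn{options} are the triples together with the \defn{singletons} $\{i\}$, one for each element $i$. A \defn{matching} is a set of pairwise disjoint triples.
\end{definition}

There are at most $n^4$ elements and at most $n^4$ options. A matching is the same thing as a proper partial $L$-edge coloring. An edge and a slot determine at most one triple, and since $G$ is simple, so do two slots. This gives the following.

\begin{observation}\label{obs:linear}
Two distinct triples share at most one element.
\end{observation}

We write $\one_g$ for the indicator vector of a set $g$ of elements, and $\one_i$ for $\one_{\{i\}}$. For a vector $h$ indexed by elements, let $h[g]=\sum_{i\in g}h(i)$.

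\paragraph{Parallel model.}
A task is \defn{in $\NC$} if a deterministic PRAM performs it with $\polylog n$ span and polynomial work; the choice of PRAM variant does not matter. Besides sorting and prefix sums, we use two standard facts. Nonsingular rational linear systems can be solved in $\NC$~\cite{berkowitz}. A graph of maximum degree $d$ can be properly vertex colored with $d+1$ colors in $\NC$~\cite{luby}.

\begin{lemma}[Hoeffding and Bernstein inequalities]\label{lem:conc}
Let $Z$ be a sum of independent random variables. Each of the following holds with probability at least $1-n^{-10}$.
\begin{enumerate}[label=(\alph*)]
\item If the $k$th summand lies in an interval of length $c_k$, then $|Z-\mathbb EZ|=O\big(\sqrt{\lambda\sum_k c_k^2}\big)$.
\item If all summands have absolute value at most $b$, then $|Z-\mathbb EZ|=O\big(\sqrt{\lambda\operatorname{Var}Z}+\lambda b\big)$.
\end{enumerate}
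\end{lemma}

The next lemma is a known consequence of the automata-fooling method of Mahajan, Ramos and Subrahmanyam~\cite{MRS} and Sivakumar~\cite{sivakumar}. The reduction is recalled in the appendix.

\begin{lemma}[Derandomizing sums]\label{lem:derand}
Let $\xi_1,\xi_2,\ldots$ be $n^{O(1)}$ independent random variables, each with an explicit distribution on $n^{O(1)}$ values. Suppose we are given $n^{O(1)}$ sums $Z_j=\sum_k z_{j,k}(\xi_k)$, with explicit summands of absolute value $n^{O(1)}$, and intervals $I_j$ such that $\sum_j\Pr[Z_j\notin I_j]\le1/2$. Then one can find in $\NC$ an outcome in which every $Z_j$ is within $n^{-10}$ of $I_j$.
\end{lemma}

The extra $n^{-10}$ is negligible in every application below.

\section{Building Blocks}\label{sec:blocks}
This section shows how to perturb a fractional matching while keeping all loads equal to $1$, and bounds the cost of doing so. Throughout, every color still in use is either \defn{active} or \defn{passive}. Slots and triples inherit the status of their color.

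\subsection{States and Pushes}\label{subsec:push}

\begin{definition}[State]
A \defn{state} consists of a set of \defn{live} elements, a set of live options, a matching $F$ of live active triples, and a positive weight $x_g$ for each live option $g$. Live options contain only live elements, the singleton of each live element is live, and
\begin{equation}\label{eq:load}
\sum_{g\ni i}x_g=1\qquad\text{for every live element } i .
\end{equation}
The triples in $F$ are \defn{heavy}, and all other live options are \defn{light}. The \defn{mass} $m_i$ is the total weight of the light options containing $i$. The \defn{normalized weight} of a light option $g$ is $\hat x_g=x_g/\prod_{i\in g}m_i$.
\end{definition}

From now on, elements and options are understood to be live. We have $m_i=1-x_f$ if $i\in f\in F$, and $m_i=1$ otherwise. In particular, passive slots have mass $1$. Also $\hat x_{\{i\}}\le1$ for all $i$. The \defn{neighborhood vector} of $i$ is
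\[
d_i=\frac1{m_i}\sum_{\text{light }g\ni i}x_g(\one_g-\one_i).
\]
It is nonnegative and its entries sum to at most $2$.

\paragraph{Procedure Push.}
Give each option a \defn{conductance} $A_g$, where $A_g=x_g$ for light $g$ and $A_f\ge0$ may be chosen freely for heavy $f$. The matrix
\[
Q=\sum_g A_g\one_g\one_g^{\mathsf T}
\]
is positive definite because of the singletons. To \defn{push} by a vector $y$ indexed by options, compute
\[
h=Q^{-1}\sum_g y_g\one_g\qquad\text{and set}\qquad x'_g=x_g+y_g-A_g\,h[g].
\]

To describe the effect of a push, define the \defn{test vector} $\phi_i=Q^{-1}d_i$ of each element $i$, and the \defn{energy} $\En(d)=d^{\mathsf T}Q^{-1}d$ of a vector $d$. Neither depends on $y$. We have
\begin{equation}\label{eq:energy}
\sum_g A_g\,\phi_i[g]^2=\phi_i^{\mathsf T}Q\phi_i=\En(d_i).
\end{equation}

\begin{lemma}\label{lem:push}
The weights $x'$ satisfy~\eqref{eq:load}. Moreover, if $\nu_i=\sum_g y_g\,\phi_i[g]$, then for every element $i$,
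\begin{align}
\sum_{\text{\rm light }g\ni i}x_g\,h[g]&=m_i\,(h(i)+\nu_i),\label{eq:light}\\
m_i\,(h(i)+\nu_i)+\sum_{\text{\rm heavy }f\ni i}A_f\,h[f]&=\sum_{g\ni i}y_g .\label{eq:row}
\end{align}
\end{lemma}

\begin{proof}
We have $\sum_gA_gh[g]\one_g=Qh=\sum_gy_g\one_g$, so the loads do not change. Taking the inner product with $\phi_i$ gives $\langle d_i,h\rangle=\langle\phi_i,Qh\rangle=\nu_i$. Now \eqref{eq:light} follows from the definition of $d_i$, and \eqref{eq:row} is row $i$ of the identity $Qh=\sum_gy_g\one_g$.
\end{proof}

Thus $h(i)$ is determined by the perturbation at $i$, up to the error terms $\nu$. These errors are linear in $y$, and \eqref{eq:energy} bounds their coefficients.

\subsection{The Energy of a Neighborhood}\label{subsec:energy}

\begin{definition}[Regular state]\label{def:regular}
For $r\ge1$, a state is \defn{$r$-regular} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
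\item $\hat x_g\le (r/K)\,\hat x_{\{j\}}$ for every light triple $g$ and every slot $j\in g$.
\item $\hat x_g\le (r/K)\,\hat x_{\{j\}}$ for every passive triple $g$ and every passive slot $j$, whether or not $j\in g$.
\item The passive triples containing any given edge have total normalized weight at least $1/r$.
\item $\hat x_{\{i\}}\ge1/(rn)$ for every element $i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:energy}
In an $r$-regular state, with any conductances on the heavy triples, $\En(d_i)\le16r^2/K$ for every element $i$. If in addition $F=\varnothing$ and $16r^2\le K$, then $|\phi_i[g]|\le24r/\sqrt K$ for all $i$ and $g$.
\end{lemma}

\begin{proof}
The function $\sqrt{\En}$ is a norm. Suppose that $d=\sum_gz_g\one_g$ with $z$ supported on light options, and let $\phi=Q^{-1}d$. By Cauchy--Schwarz, $\En(d)=\sum_gz_g\phi[g]\le(\sum_gz_g^2/x_g)^{1/2}\En(d)^{1/2}$. Hence
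\begin{equation}\label{eq:flow}
\En\Big(\sum_gz_g\one_g\Big)\le\sum_g z_g^2/x_g .
\end{equation}
Using only singletons in \eqref{eq:flow}, we get
\begin{equation}\label{eq:absorb}
0\le d(j)\le\gamma\,x_{\{j\}}\ \text{ for all } j\quad\Longrightarrow\quad\En(d)\le\gamma\|d\|_1 .
\end{equation}

Write $d_i=a+b$, where $a$ is supported on slots and $b$ on edges. If $d_i(j)>0$, then by Observation~\ref{obs:linear} exactly one light triple $g$ contains both $i$ and $j$, and
\[
d_i(j)=x_g/m_i\le\hat x_g\,m_j .
\]

\emph{The slot part.} For a slot $j$, condition (R1) gives $a(j)\le(r/K)\,x_{\{j\}}$. So $\En(a)\le2r/K$ by \eqref{eq:absorb}.

\emph{The edge part.} The singletons of edges may be too small to absorb $b$, so we pass $b$ on to the passive slots. Each triple contains one edge, so $\|b\|_1\le1$. By (R1), every light triple has normalized weight at most $r/K$, so $b(e)\le(r/K)\,m_e$.

Let $P_e\ge1/r$ be the total normalized weight of the passive triples containing $e$. For each such triple $g$, put $z_g=b(e)\hat x_g/P_e$. Then $\sum_gz_g\one_g=b+b'$, where $b'\ge0$ is supported on passive slots and $\|b'\|_1\le2$. These triples have $x_g=\hat x_gm_e$, so \eqref{eq:flow} gives
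\[
\En(b+b')\le\sum_e\frac{b(e)^2}{P_em_e}\le\frac{r^2}{K}.
\]
A passive slot $j$ lies in at most one triple of each edge. By (R2),
\[
b'(j)\le\sum_e \frac{b(e)}{P_e}\cdot\frac rK\,x_{\{j\}}\le\frac{r^2}K\,x_{\{j\}},
\]
and so $\En(b')\le2r^2/K$ by \eqref{eq:absorb}. Since $d_i=a+(b+b')-b'$, the triangle inequality gives $\sqrt{\En(d_i)}\le4r/\sqrt K$.

For the last claim, let $F=\varnothing$. Then $\one_j=\sum_{g\ni j}x_g\one_g-d_j$, so $\sqrt{\En(\one_j)}\le1+4r/\sqrt K\le2$ by \eqref{eq:flow}. Therefore
\[
|\phi_i(j)|=|\one_j^{\mathsf T}Q^{-1}d_i|\le\sqrt{\En(\one_j)\En(d_i)}\le8r/\sqrt K ,
\]
and an option has at most three elements.
\end{proof}

\subsection{Choosing the Candidates}\label{subsec:candidates}
Next we find a matching that no test vector can distinguish from a scaled copy of the active weights. In the rest of the paper $r$ is a constant, and implicit constants may depend on it.

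\begin{lemma}\label{lem:candidates}
There is a number $\pi=\Theta(1/\lambda)$, depending only on $n$, with the following property. Given an $r$-regular state without heavy triples, one can find in $\NC$ a matching $F$ of active triples such that, for every element $i$,
\[
\Big|\sum_{f\in F}\phi_i[f]-\pi\sum_{\text{\rm active }g}x_g\,\phi_i[g]\Big|=O\big(\lambda^4/\sqrt K\big),
\]
where the second sum is over the active triples.
\end{lemma}

\begin{proof}
Let $\sigma=24r/\sqrt K$. By \eqref{eq:energy} and Lemma~\ref{lem:energy}, we have $\sum_gx_g\phi_i[g]^2\le\sigma^2$ and $|\phi_i[g]|\le\sigma$.

\emph{Sampling.} Put each active triple $g$ into a set $S$ independently with probability $x_g$. By Lemma~\ref{lem:conc}(b), each of the following fails with probability at most $n^{-10}$ for each $i$:
\[
|\{g\in S:i\in g\}|=O(\lambda),\qquad
\Big|\sum_{g\in S}\phi_i[g]-\sum_{\text{active }g}x_g\phi_i[g]\Big|=O(\lambda\sigma),\qquad
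\sum_{g\in S}\phi_i[g]^2=O(\lambda\sigma^2).
\]
Lemma~\ref{lem:derand} finds a set $S$ satisfying all of them. So there is an integer $\kappa=\Theta(\lambda)$, depending only on $n$, such that each member of $S$ meets at most $\kappa$ others.

\emph{Removing conflicts.} Give each $f\in S$ a random bit. Let $X_f$ consist of this bit, the bits of the other members of $S$ that meet $f$, and enough additional private bits to make $|X_f|=\kappa+1$. All bits are independent and equal $1$ with probability $1/\kappa$. Put $f$ into $F$ if its own bit is $1$ and the other bits of $X_f$ are $0$. Then $F$ is a matching, and each $f\in S$ belongs to it with probability $\pi=\kappa^{-1}(1-1/\kappa)^\kappa$. Hence $Y_i=\sum_{f\in F}\phi_i[f]$ has mean $\pi\sum_{f\in S}\phi_i[f]$.

Each bit lies in at most $\kappa+1$ of the sets $X_f$. By vertex coloring, we can therefore partition the bits in $\NC$ into $O(\kappa^2)$ groups, each containing at most one bit of every $X_f$. We fix the groups one after another.

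Given the earlier groups, the conditional expectation of $Y_i$ is an explicit affine function of the bits in the current group. The coefficient of a bit $\xi$ has absolute value at most $\sum_{f:\xi\in X_f}|\phi_i[f]|$. By Cauchy--Schwarz, the squares of the coefficients sum to at most $(\kappa+1)\sum_{f\in S}\phi_i[f]^2=O(\lambda^2\sigma^2)$. By Lemmas~\ref{lem:conc}(a) and~\ref{lem:derand}, we can fix the group so that every conditional expectation changes by $O(\lambda^{3/2}\sigma)$. After all groups are fixed, each $Y_i$ is within $O(\lambda^{7/2}\sigma)$ of its original mean.
\end{proof}

\section{The Algorithm}\label{sec:alg}
The algorithm is a sequence of nibbles, each of which colors a small fraction of the edges with active colors. We first describe one nibble, then the order in which colors become active, and finally the complete procedure.

\subsection{One Nibble}\label{subsec:nibble}
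The basic step moves some heavy weights slightly up or down. We measure progress with the potential $U(w)=\sqrt{w(1-w)}$, which is small only when $w$ is close to $0$ or $1$.

\begin{lemma}[Move]\label{lem:move}
Given an $r$-regular state and a set $F'\subseteq F$, one can compute in $\NC$ a state with the same options and the same heavy triples, such that:
\begin{enumerate}[label=(\alph*)]
\item the weights of the triples in $F\setminus F'$ do not change;
\item $\sum_{f\in F'}U(x'_f)\le(1-\tau^2/10)\sum_{f\in F'}U(x_f)$, and each $U(x_f)$ changes by a factor $1+O(\tau)$;
\item the normalized weight of every light option changes by a factor $1+O(\tau^2)$, and by a factor $1+O(\sqrt{\lambda/K})$ if the option meets at most one member of $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_f=\tau x_f(1-x_f)$ for $f\in F'$, and $s_f=0$ for $f\in F\setminus F'$. Use the conductances $A_f=s_f^2$. We push by $y_f=\epsilon_fs_f$ on heavy triples and $y_g=0$ on light options, for signs $\epsilon_f\in\{-1,1\}$.

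\emph{Choosing the signs.} We have $\nu_i=\sum_f\epsilon_fs_f\phi_i[f]$. By \eqref{eq:energy} and Lemma~\ref{lem:energy},
\[
\sum_fs_f^2\,\phi_i[f]^2\le\En(d_i)=O(1/K).
\]
So Lemmas~\ref{lem:conc}(a) and~\ref{lem:derand} give signs with $|\nu_i|\le\rho$ for all $i$, where $\rho=O(\sqrt{\lambda/K})\le\tau^2$. Negating all signs preserves these bounds. We can therefore also arrange that
\begin{equation}\label{eq:sign}
\sum_{f\in F'}\epsilon_f(1-2x_f)U(x_f)\le\tau^2\sum_{f\in F'}U(x_f).
\end{equation}
The right-hand side leaves room to evaluate the square roots approximately.

\emph{The size of $h$.} If $i$ lies in no member of $F'$, then \eqref{eq:row} gives $h(i)=-\nu_i$. If $i\in f\in F'$ and $w=x_f$, it gives
\[
h(i)=\epsilon_f\tau w-\nu_i-\tau^2w^2(1-w)\,h[f].
\]
So $H=\max_{i\in f}|h(i)|$ satisfies $H\le\tau+\rho+3\tau^2H$, and hence $H\le2\tau$.

\emph{Heavy triples.} Part (a) is immediate. For $f\in F'$, the new weight is $w'=w+u\,w(1-w)$ with $u=\epsilon_f\tau+O(\tau^3)$. In particular $0<w'<1$, and
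\[
\frac{U(w')}{U(w)}=\sqrt{1+u(1-2w)-u^2w(1-w)}=1+\frac{\epsilon_f\tau(1-2w)}2-\frac{\tau^2}8+O(\tau^3),
\]
where we used $(1-2w)^2+4w(1-w)=1$. Together with \eqref{eq:sign}, this proves (b).

\emph{Light options.} Here $x'_g=x_g(1-h[g])>0$, and \eqref{eq:light} gives $m'_i=m_i(1-h(i)-\nu_i)$. Thus
\[
\frac{\hat x'_g}{\hat x_g}=\frac{1-\sum_{i\in g}h(i)}{\prod_{i\in g}(1-h(i)-\nu_i)} .
\]
This ratio is always $1+O(\tau^2)$. Suppose that $g$ meets at most one member of $F'$. By Observation~\ref{obs:linear}, all elements of $g$ except possibly one then satisfy $|h(i)|\le\rho$, and the ratio is $1+O(\rho)$.
\end{proof}

Let $\delta=\theta\pi=\Theta(\lambda^{-7})$. Let $a_g=1$ if $g$ is an active triple and $a_g=0$ otherwise. In a state without heavy triples, let $\alpha_i=\sum_{g\ni i}a_gx_g\in[0,1]$ be the active weight at $i$.

\begin{lemma}[Nibble]\label{lem:nibble}
Given an $r$-regular state without heavy triples, one can compute in $\NC$ a matching $M$ of active triples and a new state without heavy triples, as follows. The new elements are the old ones not covered by $M$. The new options are a subset of the old ones, and include every singleton and passive triple disjoint from all members of $M$. Each new option $g$ has weight
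\begin{equation}\label{eq:nibble}
x_g\cdot\exp\Big(\delta\sum_{i\in g}\alpha_i-\delta a_g+O(\lambda^{-12})\Big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{\textbf{Step 1:} create the heavy triples.} Take $F$ from Lemma~\ref{lem:candidates}, and let $\chi_i\in\{0,1\}$ indicate whether $F$ covers $i$. With all options still light, push by
\[
y_g=\begin{cases}\theta-\delta x_g&\text{if }g\in F,\\ -\delta a_gx_g&\text{otherwise.}\end{cases}
\]
By Lemma~\ref{lem:candidates}, $\nu_i=O(\theta\lambda^4/\sqrt K)=O(\theta^2)$. So \eqref{eq:row} gives $h(i)=\theta\chi_i-\delta\alpha_i+O(\theta^2)$, and all weights stay positive.

Now declare the members of $F$ heavy. By (R1), each has new weight $\theta+O(1/K)$, so the new masses are $1-\theta\chi_i+O(\theta^2)$. The normalized weight of a light option $g$ becomes
\[
x_g\cdot\frac{1-\delta a_g-\sum_{i\in g}(\theta\chi_i-\delta\alpha_i)+O(\theta^2)}{\prod_{i\in g}(1-\theta\chi_i+O(\theta^2))}.
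\]
Since $\delta\le\theta$ and $\theta^2=\lambda^{-12}$, this has the form \eqref{eq:nibble}.

\emph{\textbf{Step 2:} drive the heavy weights to $0$ or $1$.} Choose a prime $q\in[\lambda^{16},2\lambda^{16}]$. Assign to the triples $f\in F$ distinct polynomials $\psi_f$ over $\mathbb F_q$ of degree less than $\lambda$; there are $q^\lambda\ge n^4$ of them. For each $(k,z)\in\mathbb F_q^2$ in lexicographic order, apply Lemma~\ref{lem:move} with $F'=\{f:\psi_f(k)=z\}$.

Two members of $F$ move together fewer than $\lambda$ times, and a light option meets at most three members of $F$. So over any initial segment of the $q^2$ moves, a normalized weight changes by a factor
\[
\exp\big(O(q^2\sqrt{\lambda/K}+\lambda\tau^2)\big)=\exp\big(O(\lambda^{-12})\big).
\]
In particular, all normalized weights stay within a factor $2$ of the original weights. By induction every intermediate state is $4r$-regular, so Lemma~\ref{lem:move} does apply.

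For each $k$, every member of $F$ moves exactly once. Hence at the end
\[
\sum_{f\in F}U(x_f)\le n^4(1-\tau^2/10)^q\le n^4\exp(-\lambda^2/10)\le n^{-10},
\]
and every heavy weight is within $2n^{-20}$ of $0$ or $1$.

\emph{\textbf{Step 3:} commit.} Let $M$ consist of the heavy triples of weight greater than $1/2$. Delete their elements, all options containing those elements, and the remaining heavy triples. Every deleted element has mass at most $2n^{-20}$. So a surviving element loses total weight at most $(n^4+1)\cdot2n^{-20}\le n^{-15}$, which we add to its singleton to restore \eqref{eq:load}. By (R4), this changes the singleton by a factor $1+O(n^{-14})$. Finally, every surviving element had mass $1-O(n^{-20})$, so the weight of each surviving option is within a factor $1+O(n^{-14})$ of its normalized weight after Step~2. This proves \eqref{eq:nibble}.
\end{proof}

\subsection{Splitting the Palette}\label{subsec:palette}
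Let $R=3\lambda^2K$. Let $J$ be the largest integer with $R+\sum_{j=1}^J2^jK\le\ell$. Then $J\ge1$ and $2^J\le n$. Put $D_j=2^jK$ for $1\le j<J$, and $D_J=\ell-R-\sum_{j<J}D_j$. By the maximality of $J$, we have $2^jK\le D_j\le3\cdot2^jK$ for all $j$.

\paragraph{Procedure Split.}
We partition the colors into \defn{classes} $1,\dots,J$ and a \defn{reserve}, also called class $0$, which consists of $3\lambda$ \defn{parts}. Suppose each color independently joins class $j\ge1$ with probability $D_j/\ell$, and each part with probability $\lambda K/\ell$. Write $p(e,X)=\sum_{c\in X}p(e,c)$. By Lemmas~\ref{lem:conc}(b) and~\ref{lem:derand}, we find in $\NC$ a partition such that, for every edge $e$,
\begin{equation}\label{eq:split}
\tfrac12D_j\le p(e,\text{class }j)\le2D_j\quad(1\le j\le J),\qquad
\tfrac12\lambda K\le p(e,X)\le2\lambda K\quad(X\text{ a part}).
\end{equation}

Set $\beta_c=1-2^{-j}$ if $c$ is in class $j\ge1$, and $\beta_c=\lambda^{-2}$ if $c$ is in the reserve. For $1\le j\le J+1$, define
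\[
W_j(e)=1+\sum_{c\text{ in classes }0,\ldots,j-1}\beta_c\,p(e,c),\qquad W(e)=W_{J+1}(e).
\]
By \eqref{eq:split}, the reserve contributes between $\frac32K$ and $6K$ to this sum, and class $k\ge1$ contributes between $2^kK/4$ and $6\cdot2^kK$. Therefore
\begin{equation}\label{eq:W}
W_j(e)-1=\Theta(2^jK).
\end{equation}

In the \defn{initial state}, all elements and options are live and no triple is heavy. The weights are
\[
x^0_{g_{e,c}}=\frac{\beta_c\,p(e,c)}{W(e)},\qquad x^0_{\{e\}}=\frac1{W(e)},
\]
and the singleton of each slot has the weight required by \eqref{eq:load}.

\begin{observation}\label{obs:initial}
The singleton of every slot $(v,c)$ has initial weight at least $1-\beta_c>0$.
\end{observation}

\begin{proof}
By \eqref{eq:split}, $W(e)\ge\ell-2R-6KJ\ge\ell-\lambda^3K=\Delta$. So the triples containing $(v,c)$ have total weight at most $\beta_c\sum_{e\ni v}p(e,c)/\Delta\le\beta_c$.
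\end{proof}

\subsection{Complete Algorithm and its Analysis}\label{subsec:complete}
Algorithm~\ref{alg:main} processes the classes from the largest to the smallest. The reserve stays passive throughout, and is used at the end for the few edges that remain.

\begin{algorithm}[H]
\caption{Rounding a fractional list edge coloring}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} an instance of Problem~\ref{prob:round}, normalized as in Section~\ref{sec:prelim}
\STATE \textbf{Output:} a proper $L$-edge coloring
\STATE split the palette and form the initial state (Section~\ref{subsec:palette})
\FOR{phase $j=J,J-1,\ldots,1$}
\STATE make class $j$ active and classes $0,\ldots,j-1$ passive
\FOR{$\lceil20\lambda/\delta\rceil$ iterations}
\STATE perform a nibble (Lemma~\ref{lem:nibble}), and give $e$ the color $c$ for every $g_{e,c}\in M$
\ENDFOR
\STATE delete the slots and triples of class $j$, adding each triple's weight to the singleton of its edge\label{line:delete}
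\ENDFOR
\FOR{each of the $3\lambda$ parts of the reserve}
\STATE color at least half of the uncolored edges with colors from this part\label{line:finish}
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{restatedMain}
Algorithm~\ref{alg:main} can be implemented in $\NC$ and outputs a proper $L$-edge coloring.
\end{restatedMain}

\begin{proof}
We track the weights, deduce that every state is regular, and then bound what is left after the last phase.

\paragraph{Tracking the weights.}
For an element $i$, let $\Lambda_i=\exp(\delta\sum\alpha_i)$, where the sum is over the nibbles performed so far. Let $t$ be $\delta$ times the number of nibbles performed in the current phase. We claim that between nibbles every option satisfies
\begin{equation}\label{eq:track}
x_g=x^0_g\cdot\exp(-a_gt+\eta_g)\prod_{i\in g}\Lambda_i\qquad\text{with }|\eta_g|\le\lambda^{-2}.
\end{equation}
Initially $\eta_g=0$. We show below that \eqref{eq:track} makes the state $r$-regular for an absolute constant $r$, and that it makes line~\ref{line:delete} change each $\eta_g$ by $O(n^{-17})$. By Lemma~\ref{lem:nibble}, a nibble changes each $\eta_g$ by $O(\lambda^{-12})$. There are $O(J\lambda/\delta)=O(\lambda^9)$ nibbles, so $|\eta_g|=O(\lambda^{-3})$ at all times. The claim then follows by induction.

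\paragraph{Regularity.}
Assume that \eqref{eq:track} has held so far, and let $j$ be the current phase. Passive slots have $\Lambda_i=1$, and active slots have $1\le\Lambda_i\le\exp(t)$. For an edge $e=uv$, put $\mu_e=\Lambda_e/W(e)$, which never decreases. Up to the factors $\exp(\eta_g)\in[1/2,2]$, the weights are as follows:
\[
\begin{array}{ll}
\text{singleton of $e$:}&\mu_e,\\[2pt]
\text{singleton of $(v,c)$:}&\text{at least }(1-\beta_c)\,\Lambda_{(v,c)},\\[2pt]
\text{passive triple $g_{e,c}$:}&\beta_c\,p(e,c)\,\mu_e,\\[2pt]
\text{active triple $g_{e,c}$:}&\beta_c\,p(e,c)\,\mu_e\,\Lambda_{(u,c)}\Lambda_{(v,c)}\exp(-t).
\end{array}
\]
All passive triples of an uncolored edge $e$ are still live, so \eqref{eq:load} gives $\mu_eW_j(e)\le2$. At the start of the phase we had $t=0$ and $\Lambda_i=1$ for all slots, so \eqref{eq:load} gave $\mu_eW_{j+1}(e)\ge1/2$. By \eqref{eq:W}, throughout the phase
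\[
\mu_e=\Theta\big(2^{-j}/K\big),
\]
with absolute constants.

The passive triples of $e$ thus have total weight at least $\mu_e(W_j(e)-1)/2=\Omega(1)$, which is (R3). Every color in use has $1-\beta_c\ge2^{-j}$, so every slot $i$ satisfies
\begin{equation}\label{eq:slot}
x_{\{i\}}\ge2^{-j-1}\Lambda_i .
\end{equation}
A passive triple has weight $O(2^{-j}/K)$. This gives (R2), and also (R1) for passive triples. An active triple containing the slot $i$ has weight at most $2\mu_e\Lambda_i$, because its other slot $i'$ has $\Lambda_{i'}\le\exp(t)$. With \eqref{eq:slot}, this gives (R1) for active triples. Finally, (R4) follows from \eqref{eq:slot}, from $2^J\le n$, and from $\mu_e\ge1/W(e)\ge1/(2n)$.

\paragraph{The end of a phase.}
Weights are at most $1$, so \eqref{eq:slot} gives $\Lambda_i\le2n$ for every slot. At the end of the phase $t\ge20\lambda$, so $\exp(-t)\le n^{-20}$. Each active triple of $e$ then has weight at most $8n^{-18}\mu_e$, and there are at most $n$ of them. The singleton of $e$ has weight at least $\mu_e/2$, so line~\ref{line:delete} changes it by a factor $1+O(n^{-17})$. This completes the proof of \eqref{eq:track}.

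\paragraph{Coloring the remaining edges.}
After the last phase, an uncolored edge $e$ lies only in its singleton and its reserve triples. Hence $\mu_eW_1(e)\ge1/2$, and each reserve triple $g_{e,c}$ has weight $\Omega(\lambda^{-2}p(e,c)/K)$. On the other hand, by \eqref{eq:track}, the singleton of a reserve slot has weight at least $(1-\lambda^{-2})\exp(-\lambda^{-2})\ge1-2\lambda^{-2}$. So the triples at that slot have total weight at most $2\lambda^{-2}$. It follows that
\begin{equation}\label{eq:left}
\sum_{\text{uncolored }e\ni v}p(e,c)=O(K)\qquad\text{for every vertex $v$ and reserve color $c$}.
\end{equation}

Consider line~\ref{line:finish} for a part $X$. Let $Z$ be the power of two in $(n\lambda K/4,\,n\lambda K/2]$. For each uncolored edge $e$, form a multiset with $n\,p(e,c)$ copies of each $c\in X$. By \eqref{eq:split}, we can truncate it to exactly $Z$ entries. Let the edges choose uniform entries from their multisets, pairwise independently. An edge keeps its color if no adjacent edge chose the same one.

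An edge $e'$ chooses $c$ with probability at most $4p(e',c)/(\lambda K)$. By \eqref{eq:left} and pairwise independence, a given edge therefore fails with probability $O(1/\lambda)\le1/2$. A pairwise independent sample space has polynomial size, so we try all of its points in parallel and take one that colors at least half of the edges. There are fewer than $2^{3\lambda}$ edges, so none remains at the end.

\paragraph{Correctness and cost.}
The triples selected in all nibbles are pairwise disjoint, because their elements are deleted. Each part of the reserve is used in only one round, and without conflicts. So the output is a proper $L$-edge coloring. The algorithm performs $O(\lambda^9)$ nibbles and $O(\lambda)$ other steps, each in $\NC$. Appendix~\ref{sec:appendix} shows that polylogarithmically many bits per weight suffice.
\end{proof}

\subsection{Solving Problem~\ref{prob:list}}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
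For (a), apply Theorem~\ref{thm:main} with $p(e,c)=1$ for all $c\in L(e)$.

For (b), let $\ell_0$ be the smallest list size and put $p(e,c)=\ell_0/|L(e)|$ for $c\in L(e)$. The weights of each edge sum to $\ell_0$. Every edge at $v$ has at least $(1+\varepsilon)\deg v$ colors, so the weights at each slot sum to at most $\ell_0/(1+\varepsilon)$. With $\Delta=\lceil\ell_0/(1+\varepsilon)\rceil$ we have $\ell_0-\Delta\ge\varepsilon\ell_0/2-1$, and Theorem~\ref{thm:main} applies if $C$ is large enough.

For (c), first color the vertices. Their lists have more than $\Delta$ colors, so this is a maximal independent set computation~\cite{luby}. Then remove the colors of $u$ and $v$ from the list of each edge $uv$, and apply (a).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{assadi} S. Assadi, S. Behnezhad, S. Bhattacharya, M. Costa, S. Solomon, and T. Zhang. Vizing's theorem in near-linear time. In \emph{STOC}, 2025. arXiv:2410.05240.
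\bibitem{bansal} N. Bansal. Constructive algorithms for discrepancy minimization. In \emph{FOCS}, 2010.
\bibitem{berkowitz} S. J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inform. Process. Lett.}, 18, 1984.
\bibitem{BDLP} M. Bonamy, M. Delcourt, R. Lang, and L. Postle. Edge-colouring graphs with local list sizes. arXiv:2007.14944.
\bibitem{CD} Y.-J. Chang and N. Dolatabadi. Introvert clustering for distributed graph algorithms. arXiv:2609.10044, 2026.
\bibitem{DGP} D. Dubhashi, D. A. Grable, and A. Panconesi. Near-optimal, distributed edge colouring via the nibble method. \emph{Theoret. Comput. Sci.}, 203, 1998.
\bibitem{eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 23, 2013.
\bibitem{EK} M. Elkin and A. Khuzman. Efficient parallel $(\Delta+1)$-edge-coloring. arXiv:2601.13822, 2026.
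\bibitem{FM} J. T. Fineman and S. A. Mohammadi. More efficient parallel $(\Delta+1)$-edge coloring. arXiv:2609.35693, 2026.
\bibitem{galvin} F. Galvin. The list chromatic index of a bipartite multigraph. \emph{J. Combin. Theory Ser. B}, 63, 1995.
\bibitem{GG} M. Ghaffari and C. Grunau. Work-efficient parallel derandomization II: Optimal concentrations via bootstrapping. arXiv:2311.13771, 2023.
\bibitem{GHY} J. Giliberti, M. Hajiaghayi, and C. Yun. Parallel edge coloring in square-root depth. arXiv:2611.38343, 2026.
\bibitem{GK} S. Gould and T. Kelly. Advancing the R\"odl nibble: New bounds on matchings and the list chromatic index of hypergraphs. arXiv:2511.11375, 2025.
\bibitem{HJ} R. H\"aggkvist and J. Janssen. New bounds on the list-chromatic index of the complete graph and other simple graphs. \emph{Combin. Probab. Comput.}, 6, 1997.
\bibitem{kahn} J. Kahn. Asymptotically good list-colorings. \emph{J. Combin. Theory Ser. A}, 73, 1996.
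\bibitem{KS} H. J. Karloff and D. B. Shmoys. Efficient parallel algorithms for edge coloring problems. \emph{J. Algorithms}, 8, 1987.
\bibitem{LPV} G. F. Lev, N. Pippenger, and L. G. Valiant. A fast parallel algorithm for routing in permutation networks. \emph{IEEE Trans. Comput.}, C-30, 1981.
\bibitem{LM} S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.}, 44, 2015.
\bibitem{luby} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 15, 1986.
\bibitem{MRS} S. Mahajan, E. A. Ramos, and K. V. Subrahmanyam. Solving some discrepancy problems in NC. \emph{Algorithmica}, 29, 2001.
\bibitem{molloy} M. Molloy. An improved bound for the List Colouring Conjecture. Talk abstract, UC San Diego combinatorics seminar, 2024.
\bibitem{MR} M. Molloy and B. Reed. Near-optimal list colorings. \emph{Random Structures Algorithms}, 17, 2000.
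\bibitem{NW} N. Nisan and A. Wigderson. Hardness vs randomness. \emph{J. Comput. System Sci.}, 49, 1994.
\bibitem{rodl} V. R\"odl. On a packing and covering problem. \emph{European J. Combin.}, 6, 1985.
\bibitem{sivakumar} D. Sivakumar. Algorithmic derandomization via complexity theory. In \emph{STOC}, 2002.
\bibitem{SS} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 40, 2011.
\bibitem{vizing64} V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz}, 3, 1964.
\bibitem{vizing76} V. G. Vizing. Coloring the vertices of a graph in prescribed colors. \emph{Diskret. Analiz}, 29, 1976.
\end{thebibliography}

\appendix
\section{Additional Details}\label{sec:appendix}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:derand}}]
We use the following theorem~\cite{MRS,sivakumar}. Suppose that $n^{O(1)}$ finite automata, each with $n^{O(1)}$ states, read the same string of $n^{O(1)}$ bits from left to right, and let $\varepsilon=n^{-O(1)}$. Then one can construct in $\NC$ a distribution supported on $n^{O(1)}$ strings under which every automaton accepts with probability within $\varepsilon$ of its acceptance probability on a uniform string.

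Generate each $\xi_k$ from its own block of $O(\log n)$ bits, so that the joint distribution is within total variation distance $\varepsilon$ of the given one. Round the summands to a grid of spacing $n^{-O(1)}$, fine enough that each $Z_j$ changes by at most $n^{-10}/2$. The $j$th automaton stores its position, the current block and the rounded partial sum. It accepts if the final sum is within $n^{-10}/2$ of $I_j$.

For small enough $\varepsilon$, the expected number of rejecting automata under the constructed distribution is less than $1$. We test all strings in its support in parallel and take one that every automaton accepts.
\end{proof}

\paragraph{Numerical precision.}
Exact arithmetic over polylogarithmically many pushes could produce very long numbers. We therefore round the weight of every triple down to a multiple of $2^{-\lambda^{10}}$, both initially and after each push, and reset the singletons so that \eqref{eq:load} holds exactly.

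By \eqref{eq:track} and $p(e,c)\ge1/n$, all weights between nibbles are at least $\exp(-O(\lambda))$. Within a nibble, normalized weights change by at most a factor $2$. Each heavy triple takes part in $q$ moves, so by Lemma~\ref{lem:move}(b) we always have $x_f(1-x_f)\ge\exp(-O(q\tau))=\exp(-O(\lambda^9))$. Thus all weights and masses are at least $\exp(-O(\lambda^9))$ at all times.

Each rounding therefore changes them by a factor $1+\exp(-\Omega(\lambda^{10}))$. This is absorbed by the error terms in Lemmas~\ref{lem:move} and~\ref{lem:nibble} and in \eqref{eq:track}. Consequently, every linear system that the algorithm solves has polynomial size and entries of polylogarithmic length.

\end{document}
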